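# Ernst equation, thin obstacles and differentially rotating dust discs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that self-gravitating dust discs with a prescribed law of differential rotation exist in general relativity at every field strength. The angular velocity may be any non-increasing $C^1$ function of the specific angular momentum whose integral diverges to $+\infty$, and the central redshift may be any positive number. We also prove that these discs tend to the extreme Kerr black hole when all their redshifts diverge and their angular velocities tend to a positive constant. This gives an infinite-dimensional class of connected families of equilibria leading from flat space to a black hole.

## 1 Introduction

The relativistic theory of rotating dust discs goes back to Bardeen and Wagoner [4]. They computed the rigidly rotating disc approximately, and conjectured that its exterior field tends to the extreme Kerr solution at infinite redshift. Outside a disc the Einstein equations reduce to the Ernst equation
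$$({\rm Re}\,\mathcal E)\,\Delta\mathcal E=\nabla\mathcal E\cdot\nabla\mathcal E, \tag{1.1}$$
and the matter enters through boundary conditions. Korotkin [12] found solutions of (1.1) in hyperelliptic theta functions. Solutions of this type describe the rigidly rotating disc (Neugebauer and Meinel [16]) and discs with two counter-rotating streams (Klein and Richter [11]). Klein, Korotkin and Shramchenko [10] derived the whole class from Fay's identity and Rauch's formulas, and ended with the question of boundary value problems for discs.

The explicit solutions rely on rigid rotation. For differential rotation, Ansorg and Meinel [3] fitted hyperelliptic solutions numerically to the boundary conditions. Ansorg [2] treated general profiles numerically and conjectured that every Newtonian disc extends into the relativistic regime. Both papers again found the extreme Kerr limit. In these works the boundary conditions, the positivity of the density and the absence of singularities rest on computation. The existence theorems for rotating bodies in [8, 1] are perturbative, and we know of none for differentially rotating discs.

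Here we prove existence and establish the black hole limit without a smallness assumption. The choice of data matters. Along a family of circular geodesics the specific energy $E$, the specific angular momentum $L$ and the angular velocity $\Omega$ satisfy $dE=\Omega\,dL$. Instead of a profile in the coordinate radius, as in [2], we therefore prescribe
$$E=f(L),\qquad \Omega=f'(L). \tag{1.2}$$
The central redshift is then $1/f(0)-1$, and rigid rotation corresponds to a linear $f$. We show that a disc exists for every non-decreasing concave $C^2$ function $f$ with $0<f(0)<1<\sup f$.

Relation (1.2) turns the boundary value problem into a thin obstacle problem, in which the density is a non-negative multiplier and the rim is a free boundary. We do not use integrability. As in Weinstein's work on black holes [20], we use the Ernst potential of the axial Killing field, which is a harmonic map into the hyperbolic plane even in an ergoregion. Our energy bound is a form of Brill's mass formula [5]. The comparison with the extreme Kerr map is in the spirit of Dain [6], and the relation $M=2\Omega J$ was identified as the criterion for a black hole limit by Meinel [15].

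Section 2 formulates the obstacle problem and shows that its solutions are dust discs. Section 3 proves existence, and section 4 the black hole limit. Section 5 lists the questions that remain open.

## 2 Dust discs and the thin obstacle problem

### 2.1 Field equations

We write the metric as
$$ds^2=-e^{2\nu}dt^2+\rho^2e^{-2\nu}(d\phi-\omega\,dt)^2+e^{2k-2\nu}(d\rho^2+dz^2). \tag{2.1}$$
All functions depend on $(\rho,z)$ and are even in $z$. We regard them as functions of $x$ in Euclidean $\mathbb R^3$. The area measure of the plane $z=0$ is denoted by $\delta$, and $z$-derivatives on this plane are taken from above. Surface densities are integrated over the plane, other functions over $\mathbb R^3$.

Put $\tau=\rho^2e^{-4\nu}|\nabla\omega|^2$. For a density $s\ge0$ and a function $q$ on the plane, consider
$$\Delta\nu=\tfrac12\tau+4\pi s\,\delta,\qquad {\rm div}(\rho^2e^{-4\nu}\nabla\omega)=-16\pi j\,\delta,\qquad j=\rho^2e^{-4\nu}qs. \tag{2.2}$$
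These are the vacuum equations with the boundary conditions $\nu_z=2\pi s$, $\omega_z=-8\pi qs$. If $\rho$ is read as the radius in $\mathbb R^4$, the second equation becomes
$${\rm div}(e^{-4\nu}\nabla\omega)=-16\pi e^{-4\nu}qs\,\delta\quad\text{in }\mathbb R^5. \tag{2.3}$$

We call a solution of (2.2) *regular* if $s$ and $qs$ are Hölder continuous, $S={\rm supp}\,s$ is compact, $\nu$ and $\omega$ are $C^1$ in $z\ge0$ and smooth off $S$, and
$$\nu=-M|x|^{-1}+O(|x|^{-2}),\qquad \omega=2J|x|^{-3}+o(|x|^{-3}),$$
with the corresponding expansions for derivatives. Then $\nu\le0$, since $\nu$ is subharmonic. Integration by parts gives
$$M=\frac1{8\pi}\int\tau+\int s,\qquad J=\int j,\qquad \int\tau=16\pi\int\omega j. \tag{2.4}$$
We denote by $R$ the largest value of $\rho$ on $S$.

The axial Ernst potential is $\mathcal E=X+iy$, where
$$X=\rho^2e^{-2\nu},\qquad y=-\int_0^\rho\rho^3e^{-4\nu}\omega_z\,d\rho . \tag{2.5}$$
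We have $y_z=\rho^3e^{-4\nu}\omega_\rho$. On the upper side of the plane $y=4J(\rho)$, where $J(\rho)$ is the integral of $j$ over the disc of radius $\rho$. Locally, away from $S$ and the axis, $\mathcal E$ is a harmonic map into the hyperbolic plane with metric $(dX^2+dy^2)/X^2$. (When the plane is crossed, $y$ is continued by adding a constant.) Consequently the following functions are subharmonic [17]: a convex function of $\mathcal E$, the distance between two such maps, and
$$|d\mathcal E|=(|\nabla\ln X|^2+\tau)^{1/2}.$$

We shall often use the angular velocity $a$ of the prograde null direction. Put
$$c=e^{2\nu}/\rho,\qquad a=\omega+c,\qquad \mathbf b=\nabla a/c=2\nabla\nu-\nabla\ln\rho+\rho e^{-2\nu}\nabla\omega .$$
For $\rho>0$, equations (2.2) read
$$\Delta c=\frac{|\nabla c|^2+|\nabla\omega|^2}{c}+8\pi cs\,\delta,\qquad \Delta\omega=\frac{2\nabla c\cdot\nabla\omega}{c}-16\pi qs\,\delta .$$
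Their sum is
$$\Delta a=\mathbf b\cdot\nabla a+8\pi(c-2q)s\,\delta,\qquad \mathbf b\cdot\nabla a\ge0. \tag{2.6}$$

### 2.2 Rotation laws and the obstacle

A particle of unit mass and angular momentum $L$ on a circle in the plane has energy
$$H=\omega L+e^\nu\sqrt{1+e^{2\nu}L^2/\rho^2}$$
and angular velocity $\partial_LH$. Its orbit is a geodesic of the hypersurface $z=0$ exactly when $dH/d\rho=0$ at fixed $L$.

A *rotation law* is a function $f\in C^2[0,\infty)$ with
$$f'\ge0,\qquad f''\le0,\qquad 0<f(0)\le1<\sup f.$$
We put $\mu=f(0)$ and $\Omega_0=f'(0)$, and extend $f$ to a concave $C^2$ function on $\mathbb R$ with bounded derivative.

To include the axis we use Cartesian notation. Let $x^\perp=(-x_2,x_1)$, and for $W,p\in\mathbb R^2$ set
$$\mathcal H(p)=W\cdot p+e^\nu\sqrt{1+e^{2\nu}|p|^2}-f(x^\perp\cdot p).$$
For $W=\omega x^\perp$ and $p=Lx^\perp/\rho^2$ this is $H-f(L)$.

**Lemma 1.** *There is a $C^2$ function $\psi(x^\perp,W)\ge\ln\mu$, with $\psi(0,0)=\ln\mu$, such that $\mathcal H\ge0$ for all $p$ if and only if $\nu\ge\psi$. For $\nu=\psi$ the function $\mathcal H$ has exactly one zero $p$, which is a $C^1$ function of $(x^\perp,W)$.*

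*Proof.* The function $\mathcal H$ increases with $\nu$, is positive for large $\nu$, and equals $e^\nu-\mu$ at $p=0$. This defines $\psi\ge\ln\mu$ and gives $\psi(0,0)=\ln\mu$.

Take $\nu_i\uparrow\psi$ and $p_i$ at which $\mathcal H$ is negative. Suppose that $|p_i|\to\infty$ and $p_i/|p_i|\to n$. Then $W\cdot n+e^{2\psi}\le m$, where $m=\lim_{t\to\infty}f(t\,x^\perp\cdot n)/t$. Concavity gives $f(t\,x^\perp\cdot n)\ge\mu+tm$. For $\nu=\psi$ we would get $\limsup_{t\to\infty}\mathcal H(tn)\le-\mu$, which is impossible. So the $p_i$ are bounded, and $\mathcal H$ has a zero for $\nu=\psi$.

Since $\partial_p^2\mathcal H>0$ and $\partial_\nu\mathcal H>0$, the zero is unique and the implicit function theorem applies to $\mathcal H=0$, $\partial_p\mathcal H=0$. Thus $\psi$ and $p$ are $C^1$. The gradient of $\psi$ is $-\partial_{(x^\perp,W)}\mathcal H/\partial_\nu\mathcal H$, which is again $C^1$. $\diamond$

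From now on $W=\omega x^\perp$. At the zero $p$ put $L=x^\perp\cdot p$ and $\Omega=f'(L)$. The equation $\partial_p\mathcal H=0$ shows that the velocity $e^\psi p/\sqrt{1+e^{2\psi}|p|^2}$ has the form $v\,x^\perp/\rho$ with $|v|<1$. We find
$$v=\rho e^{-2\psi}(\Omega-\omega),\qquad f(L)-Lf'(L)=e^\psi\sqrt{1-v^2},\qquad \partial_W\psi=-\frac{e^{-2\psi}v}{1+v^2}\frac{x^\perp}{\rho}. \tag{2.7}$$
We define
$$q=\frac{\Omega-\omega}{1+v^2},\qquad \lambda=1+4q\,x^\perp\cdot\partial_W\psi=\Big(\frac{1-v^2}{1+v^2}\Big)^2>0. \tag{2.8}$$
Thus $\psi,L,\Omega,v,q,\lambda$ are given, locally Lipschitz functions of $(\rho,\omega)$. For $\rho>0$, $L$ has the sign of $f'(L)-\omega$. Since $f'$ is non-increasing, $L$, $v$ and $q$ all have the sign of $\Omega_0-\omega$.

**Problem (D).** *Find a regular solution $(\nu,\omega,s)$ of (2.2), with $q$ given by (2.8), such that*
$$\nu\le\psi,\qquad s\ge0,\qquad s\,(\nu-\psi)=0\qquad\text{on }z=0 .$$

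### 2.3 The metric function $k$ and the surface layer

**Proposition 1.** *A solution of (D) defines an asymptotically flat Lipschitz metric (2.1), which is smooth and Ricci flat off $S$, the axis included. Its source is a layer of dust with proper surface density $e^{\nu-k}s(1-v^2)/(1+v^2)$. The dust moves on timelike circular geodesics and obeys (1.2).*

*Proof.* The remaining vacuum equations are
$$k_\rho-ik_z=\rho(\nu_\rho-i\nu_z)^2-\tfrac14\rho^3e^{-4\nu}(\omega_\rho-i\omega_z)^2. \tag{2.9}$$
They are compatible in $z>0$ by (2.2). We integrate them with $k=0$ on the axis and extend $k$ evenly. Then $\nabla k=O(\rho)$, so the axis is regular, and $k=O(|x|^{-2})$ at infinity.

At a point of $S$ we have $H=f(L)$ and $\partial_LH=f'(L)$. Moreover $\nu-\psi$ is maximal there along the plane, so its $\rho$-derivative vanishes. By the formula for the gradient of $\psi$ this is the geodesic equation $dH/d\rho=0$, that is,
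$$(1+v^2)\nu_\rho+\rho e^{-2\nu}v\,\omega_\rho=v^2/\rho. \tag{2.10}$$
Inserting (2.10) and the boundary values of $\nu_z,\omega_z$ into (2.9), we get
$$k_z=4\pi s\,v^2/(1+v^2)\qquad\text{on }z=0. \tag{2.11}$$
In particular $k$ is smooth off $S$. In the orthonormal frame of (2.1), the junction conditions [9] give the surface stress tensor
$$4\pi e^{k-\nu}(T_{00},T_{0\phi},T_{\phi\phi},T_{\rho\rho})=\big(2\nu_z-k_z,\ \tfrac12\rho e^{-2\nu}\omega_z,\ k_z,\ 0\big)=\frac{4\pi s}{1+v^2}\,(1,-v,v^2,0).$$
The other components vanish. This is dust with velocity $v$ and the stated density. $\diamond$

**Lemma 2.** *Every solution of (D) satisfies*
$$\int|\nabla\nu|^2\le6\pi M,\qquad M=2\int\Omega j+\int\frac{1-v^2}{1+v^2}\,s. \tag{2.12}$$

*Proof.* Equations (2.2), (2.9) and (2.11) give
$$k_{\rho\rho}+k_{zz}=-|\nabla\nu|^2+\tfrac34\tau+\frac{8\pi v^2}{1+v^2}\,s\,\delta. \tag{2.13}$$
The integral of the left side against $\rho\,d\rho\,dz$ vanishes, because $k=0$ on the axis and $k$ decays. Hence $\int|\nabla\nu|^2\le\frac34\int\tau+4\pi\int s\le6\pi M$. The second formula follows from (2.4) and $(\Omega-\omega)j=v^2s/(1+v^2)$. $\diamond$

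The next statement excludes a central hole.

**Proposition 2.** *If $\mu<1$, every solution of (D) has $s(0)>0$ and $e^{\nu(0)}=\mu$.*

*Proof.* If $s\equiv0$, then $\omega=\nu=0$, contrary to $\nu(0)\le\ln\mu$. So $M>0$, and $\gamma=k-\nu$ has a positive maximum. Put
$$A=\nu_\rho-i\nu_z-\frac1{2\rho},\qquad B=\tfrac12\rho e^{-2\nu}(\omega_\rho-i\omega_z),\qquad Z^2=A^2-B^2,\quad {\rm Re}\,Z\ge0.$$
By (2.9),
$$\gamma_\rho-i\gamma_z=\rho\Big(Z-\frac1{2\rho}\Big)\Big(Z+\frac1{2\rho}\Big), \tag{2.14}$$
so $|{\rm Im}\,Z|\le2|\nabla\gamma|$. From $|A|^2\le|B|^2+|Z|^2$ we get $({\rm Im}\,A)^2-({\rm Im}\,B)^2\le({\rm Im}\,Z)^2$. In $z>0$, equations (2.2), (2.9) and (2.13) therefore give
$$\Delta\gamma=-2\big(({\rm Im}\,A)^2-({\rm Im}\,B)^2\big)\ge-8|\nabla\gamma|^2 .$$
Thus $e^{8\gamma}$ is subharmonic there. By Hopf's lemma the maximum of $\gamma$ lies at a point of the plane where $\gamma_z<0$. By (2.11), $s>0$ at this point.

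Suppose that the point has $\rho>0$, and put $\beta=2v/(1+v^2)$. Equation (2.10) says that ${\rm Re}\,A+\beta\,{\rm Re}\,B=-\sqrt{1-\beta^2}/(2\rho)$. Hence
$$({\rm Re}\,A)^2-({\rm Re}\,B)^2\le\frac{({\rm Re}\,A+\beta\,{\rm Re}\,B)^2}{1-\beta^2}=\frac1{4\rho^2}.$$
Also ${\rm Im}\,A=-2\pi s$ and ${\rm Im}\,B=2\pi\beta s$. Now (2.14) gives $\gamma_\rho\le-4\pi^2\rho s^2(1-\beta^2)<0$, which is impossible at a maximum. So the point is the origin, and there $\nu=\psi=\ln\mu$. $\diamond$

## 3 Existence of differentially rotating discs

**Theorem 1.** *Problem (D) has a solution for every rotation law $f$ with $\mu=f(0)<1$. Hence there is an asymptotically flat spacetime whose only source is a dust disc of finite radius, with rotation law (1.2) and central redshift $1/\mu-1$. The surface density is Hölder continuous, non-negative, and positive at the centre.*

We first derive a priori bounds, then solve a penalized problem by degree theory, and finally remove the penalty. In this section constants depend only on $f$, unless stated otherwise.

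### 3.1 A priori bounds

Call a regular solution of (2.2), (2.8) *admissible* if $\nu\ge\psi$ on $S$. Solutions of (D) are admissible.

**Lemma 3.** *For an admissible solution, $0\le\omega\le\Omega_0$ and $0\le j\le\rho s/(2\mu^2)$. The function $a$ is subharmonic in $\rho>0$, and with an absolute constant*
$$a\le\frac2\rho+C\rho^{-3/2}\Big(\int\tau\Big)^{1/2}. \tag{3.1}$$

*Proof.* Since $q\le0$ where $\omega\ge\Omega_0$, testing (2.3) with $(\omega-\Omega_0)_+$ gives $\omega\le\Omega_0$. Then $q\ge0$, and so $\omega\ge0$. On $S$ we have
$$2q=\frac{e^{2\psi}}{\rho}\,\frac{2v}{1+v^2}\le c,\qquad e^\nu\ge\mu .$$
This bounds $j$, and by (2.6) it makes $a$ subharmonic.

Integration by parts gives $\int|\nabla W|^2=\int\rho^2|\nabla\omega|^2\le\int\tau$. By Sobolev's inequality, $\|\rho\omega\|_{L^6}^2\le C\int\tau$. Averaging $a\le\omega+1/\rho$ over a ball of radius $\rho/2$ yields (3.1). $\diamond$

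**Proposition 3.** *There are constants $R_0$ and $C$ such that every admissible solution satisfies $-C\le\nu\le0$ in $\mathbb R^3$, and $\nu<\psi$ at all points of the plane with $\rho\ge R_0$.*

*Proof.* We may assume $s\not\equiv0$ wherever $S$ is used, since otherwise $\nu=\omega=0$. Put $\Lambda=-\ln\mu$, so that $-\nu\le\Lambda$ on $S$.

*The radius.* Let $u(x)=\int s(x')/|x-x'|$. The function $\nu+u$ is subharmonic and vanishes at infinity. Hence $u\le-\nu\le\Lambda$ on $S$, and so $u\le\Lambda$ everywhere. From $u(0)\le\Lambda$ we get $\int_{\rho<r}s\le\Lambda r$. By Lemma 3 and (2.4),
$$J(\rho)\le C\rho^2,\qquad \int\tau\le CR^2. \tag{3.2}$$
Fix $L_1>0$ with $f(L_1)>1$. At any point of the plane where $\nu\ge\psi$ and $\rho>0$, Lemma 1 gives
$$f(L_1)\le H(L_1)\le1+aL_1 .$$
So $a$ exceeds a fixed positive number there. At $\rho=R$, (3.1) and (3.2) give $a\le2/R+CR^{-1/2}$, whence $R\le C$. Then $\int\tau\le C$, and (3.1) shows that $\nu<\psi$ on the plane for $\rho\ge R_0$.

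*The bound on the plane.* Let $\rho_1$ be the least value of $\rho$ on $S$, and let $\Pi=\{z=0,\ \rho\ge\rho_1\}$. Take $x\in\Pi\setminus S$ and put $d={\rm dist}(x,S)$, so that $d\le\rho(x)$.

The function $-\nu\ge0$ is superharmonic, and is at most $\Lambda$ at the point of $S$ nearest to $x$. Its mean over the ball $B_d(x)$ is therefore at most $8\Lambda$. Testing $\Delta\nu$ with a cutoff function, and then using the Riesz decomposition, we obtain
$$\int_{B_{3d/4}(x)}\tau\le2\int_{B_{3d/4}(x)}\Delta\nu\le Cd,\qquad \int_{B_{d/2}(x)}|\nabla\nu|\le Cd^2.$$
On $B_{d/2}(x)$ we have $\rho\ge d/2$, so the mean of the subharmonic function $|d\mathcal E|$ over this ball is at most $C/d$. Thus $|\nabla\nu|\le C/d$ on $B_{d/4}(x)$. Together with the bound on the mean of $-\nu$, this gives $-\nu\le C$ on $\Pi$.

*The bound in space.* The function $\ln((X^2+y^2)/X)$ is a Busemann function of the hyperbolic plane, hence convex. Since $\ln\rho$ is harmonic,
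$$G=\ln\frac{X^2+y^2}{\rho^2X}=-2\nu+\ln\Big(1+\frac{y^2}{X^2}\Big)$$
is subharmonic away from $\Pi$ and the axis. By (2.5) and the decay of $\nabla\omega$, $G$ is continuous on $\mathbb R^3$ and tends to zero at infinity. The axis is a polar set, so it is removable. On $\Pi$ we have $|y|=4J(\rho)\le C\rho^2\le CX$, and hence $G\le C$. The maximum principle gives $-2\nu\le G\le C$ everywhere. $\diamond$

### 3.2 The penalized problem

Let $\mathcal B$ be the space of pairs $(\nu,\omega)$ of continuous, axisymmetric, even functions vanishing at infinity, with the supremum norm. We use the following standard estimate for Newton potentials:

**(N)** Let $u$ be bounded and suppose that $|\Delta u|(B_r)\le K_0r^{1+\beta}$ for all balls of radius $r\le1$. Then the $C^\beta$ norm of $u$ if $0<\beta<1$, or its $C^{1,\beta-1}$ norm if $1<\beta<2$, is at most $C_\beta(K_0+\sup|u|)$.

Take $(\nu,\omega)\in\mathcal B$ and a bounded axisymmetric density $s$ supported in a fixed disc. Let $\hat\omega$ be the finite energy solution of
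$${\rm div}(e^{-4\nu}\nabla\hat\omega)=-16\pi e^{-4\nu}q(\rho,\omega)s\,\delta\quad\text{in }\mathbb R^5 .$$
Put $\hat\tau=\rho^2e^{-4\nu}|\nabla\hat\omega|^2$, and let $\hat\nu$ be the Newton potential with $\Delta\hat\nu=\frac12\hat\tau+4\pi s\delta$.

**Lemma 4.** *The map $(\nu,\omega,s)\mapsto(\hat\nu,\hat\omega)$ takes bounded subsets of $\mathcal B\times L^\infty$ to precompact subsets of $\mathcal B$. It is sequentially continuous for the weak-$*$ topology of $L^\infty$. If $(\hat\nu,\hat\omega)=(\nu,\omega)$, then $\nu$ and $\omega$ are Hölder continuous. If in addition $s\geq0$ is Hölder continuous, the solution is regular.*

*Proof.* Here constants depend on the norms of the data. The equation for $\hat\omega$ is uniformly elliptic. Its right side is a bounded function plus the divergence of a bounded field, both with compact support. The De Giorgi–Nash theorem [7] and the Green function bounds of [14] show that $\hat\omega$ is bounded in some $C^\alpha$ and that $|\hat\omega|\le C|x|^{-3}$.

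Caccioppoli's inequality then gives $\int_{B_r}\hat\tau\le Cr^{1+2\alpha}$ for $r\le1$. For large $|x|$ and $r\le|x|/2$, rescaling gives $\int_{B_r(x)}\hat\tau\le C|x|^{-4}r(r/|x|)^{2\alpha}$. Hence $\hat\nu$ is bounded in a Hölder norm and $|\hat\nu|\le C|x|^{-1}$. This proves precompactness.

If the data converge, the right sides converge in $H^{-1}$, by compactness of the trace. So $\hat\omega$ converges in the energy norm and $\hat\tau$ in $L^1$. With precompactness, this proves continuity.

At a fixed point with Hölder continuous $s$, Schauder estimates for the conormal problem show that first $\omega$ and then $\nu$ is $C^{1,\alpha}$ in $z\ge0$, for some $\alpha>0$. Iteration gives smoothness off $S$. The rescaled interior estimates give $\nabla\omega=O(|x|^{-4})$, so $\tau=O(|x|^{-6})$. The expansion of $\nu$ follows. That of $\omega$ follows from $\Delta_{\mathbb R^5}\omega=4\nabla\nu\cdot\nabla\omega=O(|x|^{-6})$. $\diamond$

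Fix a smooth radial cutoff $\chi\ge0$ with compact support, equal to $1$ for $|x|\le R_0+1$. For $\kappa\ge0$ put
$$h=\chi\cdot(\nu-\psi),\qquad s=\frac{\kappa\,h_+}{4\pi\lambda}\Big|_{z=0}, \tag{3.3}$$
and define $\mathcal T_\kappa(\nu,\omega)=(\hat\nu,\hat\omega)$.

By Lemma 4 this is a compact homotopy on bounded intervals of $\kappa$, and $\mathcal T_0=0$. Its fixed points are admissible. By Lemma 3 and Proposition 3 they lie in a fixed ball of $\mathcal B$. The Leray–Schauder degree [13] of $I-\mathcal T_\kappa$ on a larger ball is therefore $1$, and $\mathcal T_\kappa$ has a fixed point for every $\kappa$.

### 3.3 Removal of the penalty

Consider a fixed point and put $U=(\nu,W)$. By Proposition 3, (3.1) and $|W|\le\Omega_0\rho$, the map $U$ is bounded uniformly in $\kappa$. On $S$ we have $\chi=1$ and $\lambda\ge1/C$. Equation (2.3) is equivalent to
$$\Delta W=4(\nabla\nu\cdot\nabla\omega)\,x^\perp-16\pi q\,x^\perp s\,\delta. \tag{3.4}$$
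Note that $\rho|\nabla\omega|\le2|\nabla W|$. The chain rule, (2.8) and (3.3) now give
$$\Delta h=F+\kappa h_+\delta,\qquad |F|\le C\big(1+|\nabla U|+|\nabla W||\nabla U|\big), \tag{3.5}$$
with $F$ supported in a fixed ball. Let $\Phi$ be the Newton potential with $\Delta\Phi=F$, and put $P=\Phi-h$. Then $\Delta P=-\kappa h_+\delta$, and $P\ge0$ vanishes at infinity.

**Proposition 4.** *Uniformly in $\kappa$, the function $\Phi$ is bounded in $C^{1,1/2}$, and $\kappa h_+\le C$ on the plane.*

*Proof.* Let $K$ be the supremum of $r^{-3/4}\,{\rm osc}_{B_{2r}(x)}U$ over $x\in\mathbb R^3$ and $r\le1$. It is finite for each $\kappa$, and we first bound it uniformly. Below, oscillations are taken over $B_{2r}(x)$.

*Step 1: energy estimates.* Since $\nu$ is subharmonic, testing its equation and Caccioppoli's inequality give
$$\int_{B_{3r/2}}(\tau+s\delta)\le Cr\,{\rm osc}\,\nu,\qquad \int_{B_{3r/2}}|\nabla\nu|^2\le Cr\,({\rm osc}\,\nu)^2. \tag{3.6}$$
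Test (3.4) with $W-W(x)$ times the square of a cutoff. Using (3.6) and the boundedness of $U$, we get
$$\int_{B_r}|\nabla W|^2\le Cr\;{\rm osc}\,W\;{\rm osc}\,U. \tag{3.7}$$

*Step 2: smallness.* We claim that for small $r$
$$\int_{B_r(x)}|\nabla W|^2\le\frac{Cr}{|\ln r|}. \tag{3.8}$$
If $\rho(x)\le\sqrt r$, then ${\rm osc}\,W\le C\sqrt r$, and (3.8) follows from (3.7).

If $\rho(x)\ge\sqrt r$, rotate $B_r(x)$ about the axis. This produces at least $r^{-1/2}/C$ disjoint balls, the $i$-th of which lies within distance $Cir$ of $x$. All carry the same integral of $\tau$. Hence
$$C\ge-\nu(x)\ge\frac1{8\pi}\int\frac{\tau(x')}{|x-x'|}\ge\frac{|\ln r|}{Cr}\int_{B_r(x)}\tau .$$
Since $|\nabla W|^2\le2\tau+3\omega^2$, the claim follows.

By (3.6)–(3.8), the integral of $1+|\nabla U|+|\nabla W||\nabla U|$ over $B_r$ is at most $Cr$ for all $r\le1$. For small $r$ it is at most $Cr^{7/4}(1+K|\ln r|^{-1/2})$. So for every $\epsilon>0$,
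$$\int_{B_r}\big(1+|\nabla U|+|\nabla W||\nabla U|\big)\le K_\epsilon r^{7/4},\qquad K_\epsilon=\epsilon K+C_\epsilon,\quad r\le1. \tag{3.9}$$
By (3.5) and (N), $\|\Phi\|_{C^{3/4}}\le CK_\epsilon$.

*Step 3: the density.* Let $e$ be a horizontal vector. Put $D=P(\cdot+e)-P$ and $m=\sup|\Phi(\cdot+e)-\Phi|$. Where $D>m$ we have $h(\cdot+e)<h$, so $D$ is subharmonic there. As $D$ vanishes at infinity, $D\le m$. Thus $P$ has $C^{3/4}$ seminorm at most $CK_\epsilon$ on the plane. Being harmonic off the plane, it satisfies such a bound in $\mathbb R^3$. Testing $\Delta P=-4\pi\lambda s\delta$ gives
$$\int_{B_r}s\,\delta\le CK_\epsilon r^{7/4}.$$

*Step 4: conclusion.* By (2.2), (3.4), (3.9) and Step 3, $|\Delta U|(B_r)\le CK_\epsilon r^{7/4}$. Now (N) gives $K\le C(\epsilon K+C_\epsilon)$, with $C$ independent of $\epsilon$. Choosing $\epsilon$ small, we get $K\le C$.

Then (3.6) and (3.7) give $\int_{B_r}|\nabla U|^2\le Cr^{5/2}$. Hence $\int_{B_r}|F|\le Cr^{5/2}$, and $\Phi$ is bounded in $C^{1,1/2}$ by (N).

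Let $\mathcal D$ be the square root of the positive Laplacian of the plane, so that $\mathcal DP=\kappa h_+/2$. At a point where $h$ is maximal on the plane, $\mathcal Dh\ge0$. At this point $\kappa h_+/2\le\mathcal D\Phi\le C$. $\diamond$

We need Silvestre's regularity theorem [18] in the following form. Let $\varphi\in C^{1,1/2}(\mathbb R^2)$ have compact support. Suppose that a continuous function $P$ vanishing at infinity satisfies $P\ge\varphi$ and $\mathcal DP\ge0$, with $\mathcal DP=0$ where $P>\varphi$. Then $P\in C^{1,\alpha}$ for all $\alpha<1/2$.

*Proof of Theorem 1.* Let $\kappa\to\infty$. By Proposition 4 the densities are bounded. By Lemma 4, along a subsequence the fixed points converge in $\mathcal B$, the densities converge weak-$*$, and the limit solves (2.2). We may assume that $\Phi$ and $P$ converge uniformly, with $\Phi\in C^{1,1/2}$ in the limit.

Since $h_+\le C/\kappa$, and $\nu<\psi$ for $\rho\ge R_0$, the limit satisfies $\nu\le\psi$ on the plane. By (3.3), $s=0$ where $\nu<\psi$.

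On the plane we thus have $P\ge\max(\Phi,0)$ and $\mathcal DP=2\pi\lambda s\ge0$, and $P=\Phi$ on $S$. Silvestre's theorem applies, with $\varphi$ equal to $\Phi$ times a cutoff that is $1$ near $S$. So $\lambda s$ is Hölder continuous, and hence so is $s$. By Lemma 4 the solution is regular, and it solves (D). Propositions 1 and 2 give the remaining statements. $\diamond$

## 4 The black hole limit

In spherical coordinates $(r,\theta)$ on $\mathbb R^3$, the extreme Kerr solution of mass $m$ and angular momentum $m^2$ is
$$e^{2\nu_K}=\frac{r^2\big((r+m)^2+m^2\cos^2\theta\big)}{\mathcal A},\qquad \omega_K=\frac{2m^2(r+m)}{\mathcal A},$$
where $\mathcal A=\big((r+m)^2+m^2\big)^2-m^2\rho^2$. Its horizon corresponds to $r=0$ and has angular velocity $1/(2m)$.

By (2.7), $f(L)-Lf'(L)$ is the rate of a particle's proper time with respect to $t$. The first hypothesis below therefore says that all redshifts diverge.

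**Theorem 2.** *Let $f_n$ be rotation laws and let $\Omega_*>0$. Suppose that*
$$\epsilon_n:=\sup_{L\ge0}(f_n-Lf_n')\to0,\qquad \sup_{L\ge0}|f_n'-\Omega_*|\to0 .$$
*Then for any choice of solutions of (D) with the laws $f_n$,*
$$R_n\to0,\qquad M_n\to\frac1{2\Omega_*},\qquad J_n\to\frac1{4\Omega_*^2}.$$
*The metrics converge, with all derivatives and locally uniformly on $\mathbb R^3\setminus\{0\}$, to the extreme Kerr metric of mass $1/(2\Omega_*)$.*

The bounds of Proposition 3 degenerate in this limit and will not be used. We first show that a small disc is close to extreme Kerr. We then bound the masses and show that the discs shrink.

### 4.1 Comparison with the extreme Kerr solution

Put $Y=4J-y$ for $z>0$ and $Y=-4J-y$ for $z<0$. This function is smooth for $|x|>R$, and $X+iY$ is a harmonic map there, off the axis.

In $z>0$ we have ${\rm div}(X^{-2}\nabla y)=0$. On the plane and on the axis $0\le y\le4J$, and at infinity $y=2J(2-3\cos\theta+\cos^3\theta)+o(1)$. The maximum principle gives $|Y|\le4J$.

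Let $X_K+iY_K$ be the corresponding map of the extreme Kerr solution with $m=\sqrt J$. It has the same values $Y_K=\pm4J$ on the two half-axes, and $|Y_K|\le4J$.

**Proposition 5.** *For a solution of (D) with $\mu<1$, let $d$ be the hyperbolic distance between $X+iY$ and $X_K+iY_K$. With an absolute constant,*
$$d(x)\le\frac{C\sqrt{R(M+\sqrt J)}}{|x|}\quad\text{for }|x|\ge2R,\qquad |M-\sqrt J|\le C\sqrt{R(M+\sqrt J)}. \tag{4.1}$$

*Proof.* The function $d$ is subharmonic in $|x|>R$ off the axis. It is locally bounded near the axis, since $Y-Y_K=O(\rho^4)$ there. So it is subharmonic across the axis.

Joining the two points through the horocycle $X=\rho^2$ gives
$$d\le2|\nu|+2|\nu_K|+2\,{\rm arsinh}(4J/\rho^2)\le2|\nu|+2|\nu_K|+CJ^{1/4}\rho^{-1/2}.$$
By (2.12), $\|\nu\|_{L^6}\le C\sqrt M$. By scaling, $\|\nu_K\|_{L^6}=CJ^{1/4}$. For $|x|\ge2R$, averaging over $B_{|x|/2}(x)$ yields
$$d(x)\le C(M+\sqrt J)^{1/2}|x|^{-1/2}.$$
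Comparison with a multiple of $1/|x|$ in $|x|\ge2R$ proves the first inequality. The second follows from $2|\nu-\nu_K|\le d$ as $|x|\to\infty$. $\diamond$

### 4.2 Mass and angular momentum

In the rest of the proof $n$ is large, and constants are independent of $n$.

**Lemma 5.** *Under the hypotheses of Theorem 2,*
$$1/C\le M_n\le C,\qquad \int(1-v_n^2)s_n\to0,\qquad M_n-2\Omega_*J_n\to0 .$$

*Proof.* We omit the index $n$ on the solutions. On the plane $\nu\le\psi$ and $0\le v<1$. By (2.7),
$$a\le\omega+\frac{e^{2\psi}}\rho=\Omega+\frac{e^{2\psi}(1-v)}{\rho}\le f_n'(0)+\frac{\epsilon_n^2}{\rho}\qquad\text{on }z=0. \tag{4.2}$$
In particular $e^{2\nu}\le\rho a\le1/2$ on a fixed disc in the plane. This disc has positive capacity, so (2.12) gives $M\ge1/C$.

On $S$ we have $a>\omega+cv=\Omega\ge\Omega_*/2$. Since $\int\tau\le8\pi M$, estimate (3.1) gives $R\le C(1+M^{1/3})$. By (2.12), $J\le CM$. Then (4.1) gives $M\le C(1+M^{2/3})$, so $M\le C$.

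Finally, $4\pi\int|\nu|s\le\int|\nu|\Delta\nu=\int|\nabla\nu|^2\le C$. The part of $S$ where $e^{2\nu}<\epsilon_n$ therefore contributes at most $C/|\ln\epsilon_n|$ to $\int s$. On the rest of $S$, (2.7) gives $1-v^2\le\epsilon_n$. This proves the second statement, and the third follows from (2.12). $\diamond$

### 4.3 Shrinking of the disc

Lemma 5 still allows a limit of positive radius whose matter moves with the speed of light. We exclude it by showing that $a$ would then be constant.

**Lemma 6.** *Suppose that $\Omega_-=\inf_{L\ge0}f'>0$. Then every solution of (D) satisfies $a(\rho,0)\ge\Omega_-$ for $0<\rho\le R$.*

*Proof.* On $S$ we have $a>\Omega\ge\Omega_-$. Suppose that $a(\rho_0,0)<\ell<\Omega_-$ for some $\rho_0<R$. We work in the half-plane $\rho>0$. Note that $a\to\infty$ at the axis.

The component of $\{a<\ell\}$ containing $(\rho_0,0)$ avoids $S$. By (2.6) the minimum principle holds in it, so it is unbounded.

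Since $a$ is subharmonic, the component of $\{a>\ell\}$ containing $(R,0)$ cannot have compact closure in the half-plane. By (3.1) it lies in a strip $\rho\le{\rm const}$. In this strip $a_\rho<0$ for large $|z|$, by the expansions at infinity. Whether the component approaches the axis or is unbounded, it therefore contains a path from $(R,0)$ to the axis.

As $a$ is even, we may fold all paths into $z\ge0$. There the path from $(R,0)$ to the axis separates $(\rho_0,0)$ from infinity. This contradicts the unboundedness of the first component. $\diamond$

We use the similarity principle [19] in the following form. Let $w\in W^{1,p}_{\rm loc}$ in a plane domain, with $p>2$, and let $|\bar\partial w|\le g|w|$ with $g\in L^p_{\rm loc}$. Then either $w\equiv0$ or the zeros of $w$ are isolated.

**Proposition 6.** *Under the hypotheses of Theorem 2, $R_n\to0$.*

*Proof.* Suppose that $R_n\ge2\rho_*>0$ along a subsequence. Let $D$ be the disc of radius $\rho_*/2$ about $(\rho_*,0)$ in the $(\rho,z)$ half-plane, and let $I$ be its horizontal diameter. By (4.2) and Lemma 6, $a_n\to\Omega_*$ uniformly on $I$.

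*Step 1: bounds.* By Lemma 5, (2.4), (2.12) and (3.1), the following hold on every bounded domain with closure in $\rho>0$.

- The $a_n$ and $c_n$ are bounded, and the $\nu_n$ are bounded in $H^1$.
- The $\mathbf b_n$, and hence the $\nabla a_n=c_n\mathbf b_n$, are bounded in $L^2$.
- The $1/c_n$ are bounded in every $L^p$, $p<\infty$, by Trudinger's inequality in two dimensions.
- We have $|\mathbf b_n|\le C/|z|$, because $|d\mathcal E_n|$ is bounded in $L^2(d\rho\,dz)$ and subharmonic off the plane.

The surface term in (2.6) is $8\pi c_ns_n(1-v_n)^2/(1+v_n^2)$. By Lemma 5 it tends to zero in $L^1(I)$.

*Step 2: the limit equation.* Fix $\eta>0$ and a compact subset of $D$. By the Courant–Lebesgue lemma there is $r_0>0$, independent of $n$, with the following property. Each point of the subset is the centre of a circle in $D$, of radius at least $r_0$, on which $a_n$ oscillates by at most $\eta$.

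Inside this circle $a_n$ obeys the maximum principle, and off $I$ it obeys the minimum principle. If $I$ enters the circle, it also meets the circle, and the oscillation of $a_n$ on $I$ tends to zero. So the oscillation of $a_n$ inside the circle is at most $\eta+o(1)$.

A subsequence therefore converges locally uniformly in $D$ to a continuous, even, subharmonic function $a$, with $a=\Omega_*$ on $I$. The measures $\Delta a_n$ are bounded. Testing $\Delta(a_n-a_{n'})$ with $a_n-a_{n'}$ times a cutoff shows that $\nabla a_n\to\nabla a$ in $L^2_{\rm loc}$. We may assume that $\mathbf b_n\to\mathbf b$ weakly in $L^2$ and that $c_n\to c$ almost everywhere. Then in all of $D$,
$$\Delta a=\mathbf b\cdot\nabla a,\qquad \mathbf b=\nabla a/c,\qquad |\mathbf b|\le C/|z|,\qquad 1/c\in L^p\ \text{ for all }p<\infty. \tag{4.3}$$

*Step 3: regularity.* We shrink $D$ when necessary. Since $a$ is bounded, subharmonic and equal to $\Omega_*$ on $I$, comparison with a harmonic function in each half of $D$ gives $a-\Omega_*\le C|z|$.

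The mean of $a-\Omega_*$ over a ball of radius $r$ centred on $I$ is non-negative. Hence the mean of $|a-\Omega_*|$ over this ball is at most $Cr$. The interior gradient estimate for (4.3), applied in balls of radius $|z|/2$, now gives $|\nabla a|\le C$. Consequently $\mathbf b\in L^p$ and $a\in W^{2,p}_{\rm loc}$ for all $p<\infty$.

*Step 4: unique continuation.* The function $a$ is $C^1$, even in $z$ and constant on $I$. So $w=a_\rho-ia_z$ vanishes on $I$. By (4.3), $|\bar\partial w|\le C(1+|\mathbf b|)|w|$. The similarity principle gives $a\equiv\Omega_*$ near $(\rho_*,0)$.

By Step 1, a further subsequence of the $a_n$ converges throughout the quadrant $\rho>0$, $z>0$. The limit solves $\Delta a=\mathbf b\cdot\nabla a$ with locally bounded $\mathbf b$. The same principle gives $a\equiv\Omega_*$ in the quadrant. For large $\rho$ this contradicts (3.1). $\diamond$

*Proof of Theorem 2.* By Lemma 5 and Propositions 5 and 6, every limit point $(M,J)$ of $(M_n,J_n)$ satisfies
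$$M>0,\qquad M=2\Omega_*J,\qquad M^2=J .$$
So $M=1/(2\Omega_*)$. By (4.1), $\nu_n\to\nu_K$ and $Y_n\to Y_K$ locally uniformly off the origin, where the Kerr solution now has this mass.

The $\omega_n$ are bounded, so the interior estimates used in Lemma 4 bound all derivatives of $\nu_n$ and $\omega_n$ away from the origin. By (2.5), every limit of the $\omega_n$ has the same gradient as $\omega_K$. By (3.1) it tends to zero as $\rho\to\infty$, so it equals $\omega_K$. Convergence of the $k_n$ follows from (2.9). $\diamond$

### 4.4 Families joining flat space to the black hole

**Theorem 3.** *Let $\Omega_*>0$, and let $\vartheta\in C^2[0,\infty)$ be bounded, non-decreasing and concave, with $\vartheta(0)=1$. Put*
$$f_\mu(L)=\Omega_*L+\mu\,\vartheta(L),\qquad 0<\mu\le1 .$$
*There is a connected subset of $(0,1]\times\mathcal B$, consisting of solutions of (D) for the laws $f_\mu$, which contains flat space at $\mu=1$ and a disc of every positive central redshift. As $\mu\to0$, these discs tend to the extreme Kerr solution of mass $1/(2\Omega_*)$. In particular they have ergoregions for small $\mu$.*

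*Proof.* Extend $\vartheta$ to $\mathbb R$ as in section 2.2, and fix $\mu_1\in(0,1)$. The functions $\psi,q,\lambda$ depend continuously on $\mu$, and all estimates of section 3 are uniform for $\mu\in[\mu_1,1]$. For $\mu=1$ the bound $u\le\Lambda=0$ in the proof of Proposition 3 shows that flat space is the only admissible solution.

The degree of $I-\mathcal T_\kappa$ is $1$. For each $\kappa$, the Leray–Schauder continuation theorem [13] therefore gives a compact connected set of fixed points joining flat space to $\mu=\mu_1$. By Proposition 4 and Lemma 4, all these sets lie in one compact set. A Hausdorff limit as $\kappa\to\infty$ is connected and joins the same values of $\mu$. By the proof of Theorem 1 it consists of solutions of (D).

The union of these limits over $\mu_1$ is connected, since each contains flat space. As $\mu\to0$ the laws $f_\mu$ satisfy the hypotheses of Theorem 2. Finally, $g_{tt}>0$ on an open subset of the extreme Kerr exterior. $\diamond$

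Measured in the proper time of the centre, the difference between the angular velocities of a particle and of the centre is $\vartheta'(L)-\vartheta'(0)$. This law of differential rotation is the same for all members of the family.

## 5 Outlook

We have shown that relativistic dust discs exist for all rotation laws in the sense of section 2.2, and that the black hole limit found by Bardeen and Wagoner persists under differential rotation. The mass of the limit depends on the law only through $\Omega_*$.

We have not proved that the solution of (D) is unique. Nor have we proved that the support of the density is connected: it contains a neighbourhood of the centre, but outer rings are not excluded. For angular velocities increasing with $L$, the obstacle $\psi$ may fail to be smooth, and section 3.3 would need changes.

Equations (2.2) have an Einstein–Maxwell analogue with the complex hyperbolic plane as target. There the electromagnetic field carries angular momentum, and the maximum principle for $\omega$ is lost. It also remains open whether the discs constructed here are limits of the hyperelliptic solutions of [12, 10] uniformly up to the disc, as the computations in [2] suggest.

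## References

[1] H. Andréasson, M. Kunze, G. Rein, Rotating, stationary, axially symmetric spacetimes with collisionless matter, Commun. Math. Phys. 329 (2014).

[2] M. Ansorg, Differentially rotating disks of dust: arbitrary rotation law, Gen. Rel. Grav. 33 (2001), gr-qc/0006045.

[3] M. Ansorg, R. Meinel, Differentially rotating disks of dust, Gen. Rel. Grav. 32 (2000), gr-qc/9910045.

[4] J. M. Bardeen, R. V. Wagoner, Relativistic disks. I. Uniform rotation, Astrophys. J. 167 (1971).

[5] D. Brill, On the positive definite mass of the Bondi–Weber–Wheeler time-symmetric gravitational waves, Ann. Phys. 7 (1959).

[6] S. Dain, Proof of the angular momentum-mass inequality for axisymmetric black holes, J. Differential Geom. 79 (2008).

[7] D. Gilbarg, N. S. Trudinger, *Elliptic Partial Differential Equations of Second Order*, Springer, 1983.

[8] U. Heilig, On the existence of rotating stars in general relativity, Commun. Math. Phys. 166 (1995).

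[9] W. Israel, Singular hypersurfaces and thin shells in general relativity, Nuovo Cimento B 44 (1966).

[10] C. Klein, D. Korotkin, V. Shramchenko, Ernst equation, Fay identities and variational formulas on hyperelliptic curves, Math. Res. Lett. 9 (2002).

[11] C. Klein, O. Richter, Exact relativistic gravitational field of a stationary counterrotating dust disk, Phys. Rev. Lett. 83 (1999).

[12] D. Korotkin, Finite-gap solutions of the stationary axisymmetric Einstein equation in vacuum, Theor. Math. Phys. 77 (1988).

[13] J. Leray, J. Schauder, Topologie et équations fonctionnelles, Ann. Sci. École Norm. Sup. 51 (1934).

[14] W. Littman, G. Stampacchia, H. F. Weinberger, Regular points for elliptic equations with discontinuous coefficients, Ann. Scuola Norm. Sup. Pisa 17 (1963).

[15] R. Meinel, On the black hole limit of rotating fluid bodies in equilibrium, Class. Quantum Grav. 23 (2006).

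[16] G. Neugebauer, R. Meinel, General relativistic gravitational field of a rigidly rotating disk of dust: solution in terms of ultraelliptic functions, Phys. Rev. Lett. 75 (1995).

[17] R. Schoen, S.-T. Yau, *Lectures on Harmonic Maps*, International Press, 1997.

[18] L. Silvestre, Regularity of the obstacle problem for a fractional power of the Laplace operator, Comm. Pure Appl. Math. 60 (2007).

[19] I. N. Vekua, *Generalized Analytic Functions*, Pergamon, 1962.

[20] G. Weinstein, On rotating black holes in equilibrium in general relativity, Comm. Pure Appl. Math. 43 (1990).
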